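\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,vmargin=3.2cm,hmargin=2.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Belyi}{Bely\u{\i}}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\tr}{tr}

\title{The number of curves of a given \Belyi\ degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

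\begin{document}
\maketitle

\begin{abstract}
We prove that the number of algebraic curves of \Belyi\ degree $n$ is asymptotic to $n!/6$, by showing that a random dessin d'enfant can be recovered from its curve, up to permuting the three branch points. The main step is deterministic. If a closed Riemann surface has two equilateral triangulations, one of them with $2n$ faces, then their vertex sets either coincide or differ in at least $n^{1/4-o(1)}$ points.
\end{abstract}

\section{Introduction}

A \emph{\Belyi\ map} on a closed Riemann surface $X$ is a non-constant holomorphic map $f\colon X\to\mathbb P^1$ that is unramified outside $\{0,1,\infty\}$. Such a map exists exactly when $X$ is defined over $\overline{\Q}$ \cite{Belyi}, and the least degree of one is called the \emph{\Belyi\ degree} of $X$. This invariant was introduced by Li\c{t}canu \cite{Litcanu} and behaves like a height. It bounds the Arakelov invariants of $X$ polynomially \cite{Javanpeykar}, it is computable \cite{JV}, and only finitely many curves have bounded \Belyi\ degree. As for any height, one would like to know the growth of the counting function
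\[ \mathcal N(n)=\#\{\text{isomorphism classes of curves of \Belyi\ degree } n\}. \]

Upper bounds are easy to come by, see \cite{Litcanu}. An isomorphism class of pairs $(X,f)$, or \emph{dessin}, of degree $n$ is the same thing as a transitive pair of permutations of $n$ letters up to conjugation, and there are about $n!$ of those. The problem is that many dessins may live on the same curve: the sphere carries exponentially many. As far as we know, the best general control on this multiplicity is due to Vasudevan \cite{Vasudevan}. Addressing a question of Brooks and Makover \cite{BM} on the distribution of triangulated surfaces in moduli space, she proved that a Teichm\"uller ball of radius $1$ contains at most $C^T$ surfaces glued from $T$ equilateral triangles. Bounds of this type locate the number of curves only up to an exponential factor.

\paragraph{Random \Belyi\ maps.} Let $f_n\colon X_n\to\mathbb P^1$ be the \Belyi\ map whose monodromy is a uniform transitive pair of permutations of $n$ letters. Composing $f_n$ with the M\"obius transformations that permute $0,1,\infty$ gives six \Belyi\ maps of degree $n$ on $X_n$. We show that there are typically no others, which solves the counting problem.

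\begin{theorem}\label{thm:count}
As $n\to\infty$,
\[ \mathcal N(n)=\frac{n!}{6}\Big(1-\frac1n-\frac1{n^2}-\frac4{n^3}+O(n^{-4})\Big). \]
Moreover, for all $\eps\in(0,1/4)$ and $A>0$, with probability $1-O(n^{-A})$ the six maps above are the only \Belyi\ maps on $X_n$ of degree at most $n+n^{1/4-\eps}$.
\end{theorem}

This follows from a statement that holds for every surface. An \emph{equilateral triangulation} of $X$ is a triangulation, with loops and multiple edges allowed, that comes from a conformal identification of $X$ with a gluing of equilateral triangles. A \Belyi\ map $f$ of degree $n$ gives one with $2n$ faces and vertex set $f^{-1}\{0,1,\infty\}$.

\begin{theorem}\label{thm:gap}
For every $\eps\in(0,1/4)$ and all sufficiently large $n$ the following holds. Let $S_1,S_2$ be the vertex sets of two equilateral triangulations of the same closed Riemann surface, the first of which has $2n$ faces. Then
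\[ S_1=S_2\qquad\text{or}\qquad |S_1\triangle S_2|>n^{1/4-\eps}. \]
\end{theorem}

When both triangulations have a single vertex, this is the uniqueness of extremal discs, proved for genus at least $4$ by Girondo and Gonz\'alez-Diez \cite{GG99}. Their argument, like the work on uniform dessins in \cite{GTW}, uses that the surface is uniformized by a subgroup of a cocompact triangle group. No such description is available when the vertex degrees vary.

\begin{corollary}\label{cor:few}
Let $\eps\in(0,1/4)$ and let $g$ be large. On a closed Riemann surface of genus $g$, all equilateral triangulations with at most $g^{1/4-\eps}$ vertices have the same vertex set, and there are $O(g^2)$ of them.
\end{corollary}

In this range the exponential bound thus becomes a polynomial one. The range includes the random surfaces of \cite{BM}, which are compactifications of gluings of ideal triangles with $O(\log g)$ cusps on average. So with high probability the closed surface in that model determines the cusped surface it came from.

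\paragraph{Ideas of the proof.} Removing $S_1$ or $S_2$ from the surface gives two finite covers of the modular surface. Suppose that the two sets differ in few points. Filling in a few cusps hardly changes a hyperbolic metric away from them, a principle due to Brooks \cite{Brooks}. We use it in a quantitative form: outside a small proportion of the surface, the two metrics agree up to an error smaller than $n^{-3/2}$.

Traces in the modular group are integers, so at this precision loops of length up to $3\log n$ have exactly the same trace in the two covers. We deduce that, on most of the surface, the identification between the covers is close to a locally constant element of $\mathrm{PGL}_2(\Q)$. This is in the spirit of the closing lemmas of homogeneous dynamics \cite{EMV}. The difficulty is that we assume no expansion, and that the available traces do not distinguish a conjugation from a conjugation followed by inversion. We rule out the latter by counting paths.

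Finally, two distinct holomorphic maps that are close to the same isometry repel each other: a suitable logarithm of their distance is strictly subharmonic. This is an analytic relative of Mumford's gap principle \cite{Mumford}. It produces a flux of order $n$, and we show that the exceptional part of the surface is too small to absorb it.

\paragraph{A conjecture on the size of the gap.} The exponent $1/4$ comes from the length of the loops we need. The gap cannot be more than linear. Indeed, $\{0,1,\infty\}$ and $\{0,1,\infty,e^{i\pi/3}\}$ are vertex sets of equilateral triangulations of the sphere, and their preimages under a \Belyi\ map of degree $n$ differ in $n$ points. We expect this to be the right order.

\begin{conjecture}
In Theorem \ref{thm:gap}, one can replace $n^{1/4-\eps}$ by $cn$ for an absolute constant $c>0$.
\end{conjecture}

\tableofcontents

\section{Geometric preliminaries}

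We first collect two lemmas on holomorphic self-maps of the hyperbolic plane $\HH$, and then use them to compare the metrics attached to two triangulations. Background on dessins can be found in \cite{GG12}, and on the modular group in \cite{Shimura}.

We fix $\eps\in(0,1/4)$. The positive constants $c$ and $C$ may change from line to line and depend at most on $\eps$, and $n$ is always large. Distances $d$, open balls $B(\tau,r)$, gradients and Laplacians are hyperbolic.

\subsection{Holomorphic maps close to an isometry}

\begin{lemma}\label{lem:schwarz}
Let $P\colon\HH\to\HH$ be holomorphic and locally injective. Write $e^{-u}$ for the hyperbolic norm of its derivative, so that $u\geq0$.
\begin{enumerate}
\item We have $\Delta u=1-e^{-2u}$ and $|\nabla u|\leq2\sinh u$. Moreover $u(\tau')\leq Cu(\tau)$ if $d(\tau,\tau')\leq3$.
\item If $P$ is injective on $B(\tau,r)$ with $r\leq1$, then $|\nabla u(\tau)|\leq C/r$.
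\item Let $\omega$ be the holomorphic isometry with $\omega(\tau)=P(\tau)$ whose derivative at $\tau$ has the same argument as that of $P$. If $r\geq1$ and $u(\tau)\leq e^{-Cr}$, then $d(P,\omega)\leq e^{Cr}u(\tau)$ on $B(\tau,r)$. Moreover $P$ has an inverse branch on $B(P(\tau),r)$ which is within $e^{Cr}u(\tau)$ of $\omega^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The equation for $u$ says that the pulled back metric has curvature $-1$. It gives $0\leq\Delta u\leq2u$, so Harnack's inequality applies and yields the last claim of item 1.

For the rest, work in the unit disc with $\tau=P(\tau)=0$ and $P'(0)=e^{-u(\tau)}$. Then $\omega$ is the identity and $|\nabla u(\tau)|=|P''(0)|/(2P'(0))$. Item 2 is Bieberbach's inequality. The function $F(z)=P(z)/z$ has modulus at most $1$, so $|F'(0)|\leq1-F(0)^2$, which is the gradient bound in item 1. Since $1-F$ has non-negative real part,
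\[ |P(z)-z|\leq|1-F(z)|\leq(1-F(0))\frac{1+|z|}{1-|z|}\leq u(\tau)\,e^{d(0,z)}. \]
This gives the first claim of item 3. The second follows from Rouch\'e's theorem on $B(0,r+1)$.
\end{proof}

We write $Kv(\tau)$ for the mean of a function $v$ over $B(\tau,1)$. The function in the next lemma is the standard plurisubharmonic function on the Grauert tube of $\HH$ (compare \cite{LS}). We include the computation.

\begin{lemma}\label{lem:repulsion}
Let $P,Q\colon\HH\to\HH$ be distinct holomorphic maps, and set
\[ v=\log\tanh\frac{d(P,Q)}4,\qquad D=K|v|. \]
\begin{enumerate}
\item The function $v$ is negative and subharmonic.
\item We have $D(\tau')\leq CD(\tau)$ if $d(\tau,\tau')\leq3$, and $v\leq-D(\tau)/C$ on $B(\tau,1)$.
\item There is an absolute constant $c_0>0$ such that, if $P$ and $Q$ are within $c_0$ of the same holomorphic isometry on $B(\tau,2)$, then $Kv(\tau)\geq v(\tau)+c_0$.
\end{enumerate}
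\end{lemma}

\begin{proof}
At a point where $d=d(P,Q)>0$, let $a,b\in\mathbb C$ be the derivatives of $P$ and $Q$, written in a unit frame that is parallel along the geodesic from $P$ to $Q$. Holomorphic maps are harmonic, so the first and second variation formulas for the distance give, for any smooth $F$,
\[ \Delta F(d)=F''(d)\,|a-b|^2+F'(d)\,\frac{(|a|^2+|b|^2)\cosh d-2\operatorname{Re}(a\bar b)}{\sinh d}. \]
In our case $F'(d)=1/(2\sinh(d/2))$, and the formula simplifies to
\[ \Delta v=\frac{|a+b|^2}{4\cosh(d/2)}. \]
The points where $P=Q$ are isolated and $v\to-\infty$ there. This proves item 1. Under the assumption of item 3, Cauchy's estimates give $\Delta v\geq1/2$ on $B(\tau,1)$, and the conclusion follows.

Since $|v|$ is positive and superharmonic, its mean over $B(\tau,r)$ is non-increasing in $r$. Hence $|v|\geq D$, and the integral of $|v|$ over $B(\tau',1)\subset B(\tau,4)$ is at most $CD(\tau)$. This proves item 2.
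\end{proof}

\subsection{Filling in a few cusps}\label{sec:setting}

Let $\Gamma=\mathrm{PSL}_2(\Z)$. An equilateral triangulation of a genus $g$ surface $X$ with $2n$ faces and vertex set $S$ is the image of the Farey tessellation under a universal covering $\HH\to X\setminus S$, whose deck group is a torsion-free subgroup of index $6n$ in $\Gamma$. Here $n=2g-2+|S|$.

To prove Theorem \ref{thm:gap} we argue by contradiction. Except in Section \ref{sec:counting}, \emph{we assume from now on that}
\[ 1\leq k:=|S_1\triangle S_2|\leq n^{1/4-\eps}. \]
Set $U_1=X\setminus S_1$, $U_2=X\setminus S_2$ and $U_0=X\setminus(S_1\cap S_2)$. These three surfaces are hyperbolic, since $2g-2+|S_1\cap S_2|\geq n-k>0$. We denote their complete hyperbolic metrics by $\rho_j$ and their universal coverings by $\pi_j\colon\HH\to U_j$. For $j=1,2$ we take the coverings given by the triangulations, with deck groups $\Gamma_j\subset\Gamma$. Areas in $U_j$ are measured with $\rho_j$, so that $\area(U_1)=2\pi n$.

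For $j=1,2$, the inclusion $U_j\subset U_0$ lifts to a holomorphic map $P_j\colon\HH\to\HH$ with $\pi_0\circ P_j=\pi_j$. The function attached to $P_j$ by Lemma \ref{lem:schwarz} is the lift of
\[ u_j=\log(\rho_j/\rho_0). \]
We fix the lift $P=P_1$ and write $u=u_1$. We do not distinguish between sets or functions on $U_1$ and $\Gamma_1$-invariant ones on $\HH$.

The \emph{height} of $\tau\in\HH$ is $y(\tau)=\max_{\gamma\in\Gamma}\operatorname{Im}\gamma\tau$. As $\Gamma_j$ is torsion-free, $\pi_j$ is injective on $B(\tau,c/y(\tau))$ for $j=1,2$. The region $\{y>1\}$ of $U_1$ is a disjoint union of cusp neighbourhoods $\{\operatorname{Im}\tau>1\}/\mu\Z$, whose widths $\mu$ add up to $6n$. In particular $\area\{y>Y\}=6n/Y$ for $Y\geq1$.

\begin{lemma}\label{lem:filling}
For $j=1,2$, $p\in(1/2,1)$ and $\eta\in(0,1]$, we have
\begin{equation}\label{eq:tail}
\area\{u_j>\eta\}\leq C_p\,k\,\eta^{-p}.
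\end{equation}
Moreover, on $U_1$,
\begin{equation}\label{eq:L1}
\int_{\{y\leq n^3\}}u\leq Ck(k+\log n).
\end{equation}
\end{lemma}

\begin{proof}
By Gauss--Bonnet,
\begin{equation}\label{eq:GB}
\int_{U_j}(1-e^{-2u_j})=\area(U_j)-\area(U_0)\leq2\pi k.
\end{equation}
If $u_j$ vanishes somewhere then it vanishes identically, so assume $u_j>0$. By item 1 of Lemma \ref{lem:schwarz}, there is $t=t(p)>0$ such that
\[ \Delta(u_j^p)\geq p\,u_j^{p-1}(1-e^{-2u_j})-4p(1-p)\,u_j^{p-2}\sinh^2u_j\geq p(2p-1)\,u_j^p\qquad\text{where } u_j\leq t. \]
Choose a smooth function $\Phi$ on $(0,\infty)$ that equals $s^p$ for $s\leq t$ and is constant for $s\geq2t$. Then $\Phi(u_j)$ has bounded gradient and Laplacian. Applying the divergence theorem below higher and higher horocycles gives $\int\Delta\Phi(u_j)=0$. Together with \eqref{eq:GB}, this yields
\[ \int_{\{u_j\leq t\}}u_j^p\leq C_p\area\{u_j>t\}\leq C_pk, \]
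and \eqref{eq:tail} follows from Markov's inequality.

For \eqref{eq:L1}, consider first the connected set $\{y\leq2\}$. By item 2 of Lemma \ref{lem:schwarz}, each of its points is the centre of an embedded ball of radius $c$ on which $u$ varies by less than $1/2$. By \eqref{eq:GB} it contains a point where $u\leq1$. If the maximum of $u$ on it is $M\geq2$, we thus find disjoint such balls around points where $u=2,3,\dots,\lfloor M\rfloor$. They lie in $\{u>1\}$, so $M\leq Ck$. Using \eqref{eq:GB} again, we get $\int_{\{y\leq2\}}u\leq Ck^2$.

In a cusp of width $\mu$, the function $\phi(y)=\int_0^\mu u(x+iy)\,dx$ is convex, because $u$ is subharmonic. If the cusp is also a cusp of $U_0$, then $u$ is bounded in it, so $\phi(y)\leq\phi(1)$ for $y\geq1$. In each of the at most $k$ other cusps, $\rho_0$ is smooth in the coordinate $e^{2\pi i\tau/\mu}$. There $u\leq2\pi y/\mu+O(1)$ as $y\to\infty$, and convexity gives $\phi(y)\leq\phi(1)+2\pi y$. The sum of $\phi(1)$ over all cusps is at most $C\int_{\{y\leq2\}}u$ by Harnack's inequality. Integrating against $dy/y^2$ over $[1,n^3]$ proves \eqref{eq:L1}.
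\end{proof}

\subsection{Rational models}

The \emph{level} of $h\in\mathrm{PGL}_2^+(\Q)$ is the determinant of a primitive integer matrix representing it. It is unchanged when $h$ is multiplied on either side by an element of $\Gamma$. If $h$ has level $N$, then $y(h\tau)\leq Ny(\tau)$, as one sees by writing each $\gamma h$ as an upper triangular integer matrix times an element of $\Gamma$.

\begin{definition}
A \emph{model} is a holomorphic map $Q\colon\HH\to\HH$ such that $\pi_0\circ Q=\pi_2\circ h$ for some $h\in\mathrm{PGL}_2^+(\Q)$ of level at most $n^5$.
\end{definition}

The map $P$ is not a model, since $\pi_1$ and $\pi_2$ have different images. So for every model $Q$ we have the functions of Lemma \ref{lem:repulsion}, which we denote by $v_Q$ and $D_Q$. For $\gamma\in\Gamma_1$, let $\theta(\gamma)$ be the deck transformation of $\pi_0$ with $P\circ\gamma=\theta(\gamma)\circ P$. Then $\Gamma_1$ acts on models by $\gamma\cdot Q=\theta(\gamma)\circ Q\circ\gamma^{-1}$, and $v_{\gamma\cdot Q}\circ\gamma=v_Q$.

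\begin{lemma}\label{lem:unique}
There is a constant $A_0$ such that, if $y(\tau)\leq n^3$, then at most one model $Q$ satisfies $D_Q(\tau)\geq A_0(\log n+u(\tau))$.
\end{lemma}

\begin{proof}
Let $Q,\hat Q$ be two such models, associated with $h,\hat h$. If $A_0$ is large, then by Lemma \ref{lem:repulsion} both are within $n^{-100}e^{-u(\tau)}$ of $P$ on $B(\tau,1)$. By Cauchy's estimate, the derivative of $Q$ at $\tau$ has norm comparable to $e^{-u(\tau)}$. Since $y(h\tau)\leq n^8$, the map $Q$ is injective on $B(\tau,cn^{-8})$.

By Koebe's theorems, $Q^{-1}$ is therefore defined and $Ce^{u(\tau)}$-Lipschitz on a ball of radius $cn^{-8}e^{-u(\tau)}$ around $Q(\tau)$. After decreasing $c$, the map $\sigma=Q^{-1}\circ\hat Q$ is defined on $B(\tau,cn^{-8})$ and moves its points by at most $Cn^{-100}$. We have $\pi_2\circ h\circ\sigma=\pi_2\circ\hat h$, so $\sigma=h^{-1}\gamma\hat h$ for some $\gamma\in\Gamma_2$. Thus $\sigma$ is an element of $\mathrm{PGL}_2^+(\Q)$ of level at most $n^{10}$.

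Conjugate by an element of $\Gamma$ that moves $\tau$ to the standard fundamental domain. The matrix of determinant $1$ representing $\sigma$ is then within $Cn^{-100}\cdot n^8\cdot n^3$ of $\pm1$. So in the primitive integer matrix of $\sigma$, the off-diagonal entries and the difference of the diagonal entries are less than $1$ in absolute value. Hence $\sigma$ is the identity, and $Q=\hat Q$.
\end{proof}

\section{Proof of the theorems given a closing lemma}

A \emph{coherent family} on a measurable $\Gamma_1$-invariant set $\Omega\subset\HH$ is a $\Gamma_1$-equivariant choice of models $(Q_\tau)_{\tau\in\Omega}$ such that $Q_\tau=Q_{\tau'}$ whenever $d(\tau,\tau')\leq2$. The following closing lemma is proved in Section \ref{sec:closing}.

\begin{proposition}\label{prop:closing}
There is a coherent family on a set $\Omega$ with $\area(U_1\setminus\Omega)\leq Cn/(\log n)^5$ such that, for every $\tau\in\Omega$, the maps $P$ and $Q_\tau$ are within $c_0$ of the same holomorphic isometry on $B(\tau,2)$.
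\end{proposition}

\subsection{The gap}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
We start with an inequality valid for any coherent family on a set $V$. Setting $v=v_{Q_\tau}$ on $B(\tau,1)$ defines a $\Gamma_1$-invariant subharmonic function on the $1$-neighbourhood of $V$. For $T>0$ let $v_T=\max(v,-T)$, so that $Kv_T\geq v_T$ on $V$. On $U_1$, the operator $K$ has a symmetric Markov kernel $K(x,z)$. Since $v_T$ is bounded, the contribution of $V\times V$ below cancels, and since $v_T\leq0$ we get
\begin{equation}\label{eq:flux}
\int_V(Kv_T-v_T)=\int_V\int_{U_1\setminus V}K(x,z)\big(v_T(z)-v_T(x)\big)\,dz\,dx\leq\int_{U_1\setminus V}K\big(\mathbf 1_V|v_T|\big).
\end{equation}
We apply it twice. Fix a constant $A$, large compared with $A_0$.

\medskip\noindent\textbf{Step 1: most models are extremely close to $P$.} Take $V=\Omega$ from Proposition \ref{prop:closing} and $T=4A\log n$. At points of $\Omega$ where $v>-T$, Lemma \ref{lem:repulsion} gives $Kv_T-v_T\geq Kv-v\geq c_0$. The right-hand side of \eqref{eq:flux} is at most $T\area(U_1\setminus\Omega)$. Hence the complement $Z$ of $\{\tau\in\Omega:v(\tau)\leq-T\}$ has area $O(n/(\log n)^4)$.

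Since $\int K\mathbf 1_Z=\area(Z)$, we have $K\mathbf 1_Z\leq1/2$ outside a set of area at most $2\area(Z)$. At such points of $\Omega$ we have $K|v|\geq T/2$. Together with \eqref{eq:GB}, this shows that
\[ \Omega'=\{\tau\in\Omega:\ D_{Q_\tau}(\tau)\geq2A\log n,\ u(\tau)\leq1,\ y(\tau)\leq n^2\} \]
satisfies $\area(U_1\setminus\Omega')=O(n/(\log n)^4)$.

\medskip\noindent\textbf{Step 2: extending the family as far as possible.} Let $W$ be the set of $\tau$ with $y(\tau)\leq n^2$ for which some model $Q$ satisfies
\[ D_Q(\tau)\geq A(\log n+u(\tau)). \]
Both $D_Q$ and $u$ change by a bounded factor over a distance $3$. So if $A$ is large enough, Lemma \ref{lem:unique} shows that this model is unique, and is the same for any two points of $W$ at distance at most $3$. In particular it depends equivariantly on $\tau$. Note that $\Omega'\subset W$, with the models of Step 1.

Let $V$ be the union of $W$ and of those horoballs of $\{y\geq n^2\}$ whose boundary meets $W$. The boundary of such a horoball projects to a closed curve of length at most $6/n$ in $U_1$. Hence the points of $W$ on it are $6/n$-dense, and they all have the same model. We assign this model to the entire horoball. A point of $W$ within distance $2$ of the horoball is within distance $3$ of one of these boundary points, and distinct horoballs are far apart. We have therefore defined a coherent family on $V$.

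Let $z\notin V$ and $x\in V$ with $d(x,z)<1$, and let $Q$ be the model at $x$. We claim that
\begin{equation}\label{eq:boundary}
y(z)\leq n^3\qquad\text{and}\qquad D_Q(z)\leq C(\log n+u(z)).
\end{equation}
If $y(z)\leq n^2$, this holds because $z\notin W$. Otherwise $z$ lies in a horoball that was not added to $W$. The segment from $x$ to $z$ then meets its boundary at a point $z'\notin W$. The claim holds at $z'$, and hence at $z$ by Lemmas \ref{lem:schwarz} and \ref{lem:repulsion}.

\medskip\noindent\textbf{Step 3: the contradiction.} Apply \eqref{eq:flux} to this set $V$ and let $T\to\infty$. The integrand on the left is non-negative, and on $\Omega'$ it converges to $Kv-v\geq c_0$. The integrand on the right vanishes unless $z$ is within distance $1$ of $V$, in which case it is at most $D_Q(z)$. By Fatou's lemma, \eqref{eq:boundary} and \eqref{eq:L1},
\[ c_0\area(\Omega')\leq C\int_{\{y\leq n^3\}\setminus V}(\log n+u)\leq\frac{Cn}{(\log n)^3}+Ck(k+\log n)=o(n). \]
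This is impossible, since $\area(\Omega')\sim2\pi n$.
\end{proof}

\subsection{Counting curves}\label{sec:counting}

We now drop the assumption of Section \ref{sec:setting} and deduce the other results from Theorem \ref{thm:gap}. If two triangulations have the same vertex set, then $\pi_1=\pi_2\circ h$ for some $h\in\mathrm{PSL}_2(\R)$. This element conjugates $\Gamma_1$ to $\Gamma_2$, so it lies in the commensurator $\mathrm{PGL}_2^+(\Q)$ of $\Gamma$.

\begin{proof}[Proof of Corollary \ref{cor:few}]
The vertex sets coincide by Theorem \ref{thm:gap}, applied with $\eps/2$. Fix one of the triangulations, with $2n=O(g)$ faces. Any other is determined by the coset $\Gamma h$, and $\Gamma_1\subset\Gamma\cap h^{-1}\Gamma h$. If $h$ has level $N$, the last group has index $\psi(N)=N\prod_{p\mid N}(1+1/p)$ in $\Gamma$, so $N\leq\psi(N)\leq6n$. There are $\psi(N)$ cosets of level $N$, and hence at most $36n^2$ triangulations.
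\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
Let $\sigma_0,\sigma_1$ be independent uniform permutations of $n$ letters and $\sigma_\infty=(\sigma_0\sigma_1)^{-1}$. Call an event \emph{rare} if its probability is $O(n^{-A})$ for every $A$. Dixon \cite{Dixon} proved that the pair is transitive with probability
\[ t_n=1-\frac1n-\frac1{n^2}-\frac4{n^3}+O(n^{-4}), \]
and that the probability that it generates a group containing the alternating group $\mathfrak A_n$ has the same asymptotic expansion as $t_n$ to all orders. Call the pair, and its \Belyi\ map $f$, \emph{typical} if:
\begin{enumerate}
\item[(a)] the group $\langle\sigma_0,\sigma_1\rangle$ contains $\mathfrak A_n$;
\item[(b)] the permutations $\sigma_0,\sigma_1,\sigma_\infty$ have at most $(\log n)^2$ cycles in total;
\item[(c)] the six maps $s\circ f$, where $s$ is a M\"obius transformation permuting $0,1,\infty$, define distinct dessins.
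\end{enumerate}

We first check that transitive pairs that are not typical are rare. For (a) this is Dixon's theorem. For (b), it follows from Markov's inequality, since $2^{\#\text{cycles}}$ has mean $n+1$ for a uniform permutation. Now suppose that (a) holds and that $s\circ f$ is isomorphic to $f$, with $s$ of order $m\in\{2,3\}$. Take a base point fixed by $s$, and a free basis of the fundamental group of $\mathbb P^1\setminus\{0,1,\infty\}$ whose first element is sent to the second by $s$. A change of basis preserves the uniform measure on pairs. In the new basis, $\sigma_1=\nu\sigma_0\nu^{-1}$ for a permutation $\nu$ such that $\nu^m$ centralizes the monodromy group, so that $\nu^m=1$. There are at most $C^n(n!)^{2/3}$ such $\nu$, so this event is rare as well.

Let $f$ be typical, and let $f'$ be a \Belyi\ map of degree $n'\leq n+n^{1/4-\eps}$ on the same curve. Their vertex sets satisfy $|S_2|=|S_1|+n'-n$, so $|S_1\triangle S_2|\leq n^{1/4-\eps/2}$ by (b). Theorem \ref{thm:gap} gives $S_1=S_2$. Choose the coverings so that $f\circ\pi_1=f'\circ\pi_2$ is the modular function $\lambda$, and let $h$ be as above. Then
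\[ \Gamma_1\subset H:=\Gamma(2)\cap h^{-1}\Gamma(2)h\subset\Gamma(2), \]
and $H$ is a congruence subgroup. By (a), $\Gamma_1$ is a maximal subgroup of $\Gamma(2)$. It is not a congruence subgroup, since the non-abelian composition factors of $\mathrm{SL}_2(\Z/M\Z)$ are of the form $\mathrm{PSL}_2(\mathbb F_p)$ and $\mathfrak A_n$ is not. Hence $H=\Gamma(2)$. Comparing covolumes, $h$ normalizes $\Gamma(2)$. So $\lambda\circ h=s\circ\lambda$ for an automorphism $s$ of $\mathbb P^1\setminus\{0,1,\infty\}$, and $f'=s\circ f$. This proves the second assertion of the theorem.

In particular, the curve of a typical dessin has \Belyi\ degree $n$, and it carries exactly six dessins of degree $n$, all typical. A typical dessin comes from $n!$ pairs, and any dessin comes from at least $(n-1)!$ pairs. So there are $n!\,(t_n+O(n^{-A}))$ typical dessins and $n!\,O(n^{-A})$ others. Therefore $\mathcal N(n)=\frac{n!}6(t_n+O(n^{-A}))$ for every $A$.
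\end{proof}

\section{Proof of the closing lemma}\label{sec:closing}

We return to the setting of Section \ref{sec:setting} and prove Proposition \ref{prop:closing}. We explore $U_1$ along random paths and read each path in both hyperbolic structures. For a $2\times2$ matrix $x$, we write $\|x\|$ for the sum of the absolute values of its entries. This norm is submultiplicative. We set $\alpha=\eps/5$.

\subsection{Paths and their two readings}

Our paths are words in an alphabet whose matrices are nearly as small as their number allows.

\begin{lemma}\label{lem:alphabet}
There is a finite set $\cA\subset\mathrm{SL}_2(\Z)$ of matrices with positive entries such that:
\begin{enumerate}
\item $\cA$ generates $\Gamma$;
\item the numbers $q=|\cA|$ and $\beta=\max_{t\in\cA}\|t\|$ satisfy $\beta^2\leq q^{1+\alpha}$;
\item for each $m$, the cones spanned by the columns of the $q^m$ products $w\in\cA^m$ have disjoint interiors, and so do the cones spanned by their rows.
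\end{enumerate}
\end{lemma}

\begin{proof}
For a large integer $B$, let $\cA$ consist of the matrices $(t_{ij})\in\mathrm{SL}_2(\Z)$ with $t_{11},t_{12}\in[B,2B)$ and $t_{21}\in[t_{11},2t_{11})$. There is exactly one for each coprime top row. So $q\geq B^2/2$ and $\beta\leq12B$, which gives item 2.

The matrices in $\mathrm{SL}_2(\Z)$ with non-negative entries form a free monoid on the two elementary matrices. The column cones of two of its elements have disjoint interiors unless one is a prefix of the other, and likewise for row cones and suffixes. Starting from an element of $\cA$, any non-empty sequence of column additions makes an entry of the top row at least $2B$. Any non-empty sequence of row additions results in $t_{11}\geq2B$ or $t_{21}\geq2t_{11}$. So no element of $\cA$ is a prefix or a suffix of another, and item 3 follows.

Finally, $\cA$ contains $M_a=\left(\begin{smallmatrix}a&a+1\\2a-1&2a+1\end{smallmatrix}\right)$ and $N_a=\left(\begin{smallmatrix}a+1&a\\a+2&a+1\end{smallmatrix}\right)$ for $a=B,B+1$. The matrices $M_{B+1}M_B^{-1}=\left(\begin{smallmatrix}3&-1\\4&-1\end{smallmatrix}\right)$ and $N_{B+1}N_B^{-1}=\left(\begin{smallmatrix}0&1\\-1&2\end{smallmatrix}\right)$ are the two elementary matrices in the basis $(1,1),(1,2)$ of $\Z^2$. This gives item 1.
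\end{proof}

We identify a word with its product. Let $\ell$ be the least integer with $q^{2\ell-1}\geq n^{1+\alpha}$, so that $\ell=O(\log n)$, and set
\[ \eta=n^{-\alpha}\beta^{-6\ell},\qquad R=20\log\log n. \]
We call a probability or a proportion \emph{negligible} if it is $O(n^{-\alpha}(\log n)^C)$.

The group $\Gamma$ acts on the right on the set $E=\Gamma_1\backslash\Gamma$, which has $6n$ elements. For $e=\Gamma_1\gamma$, let $x_e=\pi_1(\gamma i)$. We say that $e$ is \emph{good} if $x_e\in U_2$ and $u_1(x_e),u_2(x_e)\leq\eta$.

\begin{lemma}\label{lem:good}
All but a negligible proportion of the elements of $E$ are good.
\end{lemma}

\begin{proof}
The map $e\mapsto x_e$ is at most two-to-one, and the $\rho_1$-balls of radius $c$ around its values are embedded and disjoint. If $u_1(x_e)>\eta$, then the ball around $x_e$ lies in $\{u_1>\eta/C\}$.

Suppose next that $u_1(x_e)\leq\eta$ but $e$ is not good. By item 3 of Lemma \ref{lem:schwarz}, the ball around $x_e$ contains an embedded $\rho_0$-ball of radius $c/2$ with the same centre. No point of this smaller ball has $u_2\leq\eta/C$, since otherwise items 1 and 3 of that lemma, applied to $P_2$, would show that $e$ is good. Its $\rho_2$-area is bounded below because $\rho_2\geq\rho_0$.

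By \eqref{eq:tail} with $p=(1+\alpha)/2$, at most $Ck\eta^{-p}$ elements are not good. We have $\beta^{6\ell}\leq Cn^{\frac32(1+\alpha)^2}$ and $\alpha<1/20$, so $\eta^{-p}\leq Cn^{3/4+4\alpha}$. As $k\leq n^{1/4-5\alpha}$, we get $k\eta^{-p}\leq Cn^{1-\alpha}$.
\end{proof}

Let $e=\Gamma_1\gamma$ be good. Choose a lift $P_2$ that sends a point above $x_e$ to $P(\gamma i)$. By Lemma \ref{lem:schwarz}, the map $G_e=P_2^{-1}\circ P\circ\gamma$ is defined on $B(i,R)$, and there is $\omega_e\in\mathrm{SL}_2(\R)$ such that
\begin{equation}\label{eq:G}
\pi_2\circ G_e=\pi_1\circ\gamma,\qquad d(G_e,\omega_e)\leq\exp(Cr)\,\eta\quad\text{on }B(i,r),\quad 1\leq r\leq R.
\end{equation}
We fix one choice of $G_e$ and $\omega_e$ for each good $e$.

Let $t\in\cA$ and suppose that $e$ and $et$ are good. On $B(i,1)$, the maps $G_e\circ t$ and $G_{et}$ lift the same map to $U_2$. So $G_e\circ t=\delta(e,t)\circ G_{et}$ for some $\delta(e,t)\in\Gamma_2$. By \eqref{eq:G}, we may choose the sign of the integer matrix $\delta(e,t)$ so that
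\[ \tilde t:=\omega_e^{-1}\,\delta(e,t)\,\omega_{et}=t+O(\eta). \]
A word $w=t_1\cdots t_m$ is a \emph{good path from $e$} if $e,et_1,\dots,ew$ are all good. We then let $\delta(e,w)$ and $\tilde w$ be the products of the above matrices along the path. The starting point is implicit in the notation $\tilde w$. For $m\leq3\ell$ we have
\begin{equation}\label{eq:words}
\tilde w=\omega_e^{-1}\,\delta(e,w)\,\omega_{ew},\qquad\|\tilde w-w\|\leq C\ell\eta\beta^m.
\end{equation}

\subsection{Paths with the same endpoints}

A \emph{class} of length $m\leq3\ell$ is the set of all good paths of length $m$ with a given starting point $e$ and a given endpoint. We call it \emph{rich} if it has at least $(\log n)^2$ elements.

We equip $M_2(\R)$ with the non-degenerate symmetric form $\langle x,x'\rangle=\tr(x\overline{x'})$, where $\bar x$ is the adjugate of $x$. Recall that its linear isometries of determinant $1$ are the maps $x\mapsto\kappa x\kappa'^{-1}$, and those of determinant $-1$ are the maps $x\mapsto\kappa\bar x\kappa'^{-1}$, where $\kappa,\kappa'\in\mathrm{GL}_2(\R)$ have equal determinants.

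\begin{lemma}\label{lem:rich}
Let $\cC$ be a rich class.
\begin{enumerate}
\item There are $w_0,w_1,w_2\in\cC$ that span a non-degenerate three-dimensional subspace and such that, with $x_j=w_jw_0^{-1}$, the matrices $1,x_1,x_2,x_1x_2$ form a basis of $M_2(\R)$.
\item There is an isometry $I$ of $M_2(\R)$ such that $\tilde w=I(w)$ for all $w\in\cC$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $w_0\in\cC$. The elements $ww_0^{-1}$ are distinct in $\Gamma$, have word length $O(\log n)$, and lie in the stabilizer of $e$, which is a free group. Infinite cyclic subgroups of the virtually free group $\Gamma$ are uniformly undistorted, so each contains only $O(\log n)$ elements of this length. Hence two of our elements, $x_1$ and $x_2$, do not commute in $\Gamma$. In a torsion-free discrete group this means that they have no common fixed point in $\mathbb P^1(\mathbb C)$, that is, $\tr(x_1x_2x_1^{-1}x_2^{-1})-2\neq0$. Up to sign, this number is the determinant of $(1,x_1,x_2,x_1x_2)$, and half the Gram determinant of $(w_0,w_1,w_2)$. This proves item 1.

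For $w,w'\in\cC$, both $\langle w,w'\rangle$ and $\langle\tilde w,\tilde w'\rangle=\tr(\delta(e,w)\delta(e,w')^{-1})$ are integers. By \eqref{eq:words} they differ by at most $C\ell\eta\beta^{6\ell}<1$, so they are equal. By Witt's theorem there is an isometry $I_0$ with $I_0(w_j)=\tilde w_j$ for $j=0,1,2$. Let $z$ span the orthogonal complement of the $w_j$. For $w\in\cC$, the vectors $w$ and $I_0^{-1}(\tilde w)$ have the same projection to $z^\perp$. Their coordinates $s(w)$ and $s'(w)$ along $z$ satisfy $s(w)s(w')=s'(w)s'(w')$ for all $w,w'$. So $s'=s$ or $s'=-s$, and we take for $I$ either $I_0$ or its composition with the reflection in $z^\perp$.
\end{proof}

We call a class \emph{direct} if it is rich and $I$ can be chosen of determinant $1$. Suppose that we extend all paths of a rich class by fixed good paths $a$ and $a'$ at the two ends, keeping the length at most $3\ell$. The resulting paths lie in one class, which is again rich. If it is direct, with isometry $I$, then the original class is direct, with isometry $x\mapsto\tilde a^{-1}I(axa')\,\tilde a'^{-1}$.

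Direct classes are the source of our rational models.

\begin{lemma}\label{lem:rational}
Let $\cC$ be a direct class of length at most $2\ell$ starting at $e$. There is a unique $h=h(\cC)\in\mathrm{PGL}_2(\R)$ such that
\begin{equation}\label{eq:conj}
h\,(ww'^{-1})\,h^{-1}=\delta(e,w)\,\delta(e,w')^{-1}\qquad\text{for all }w,w'\in\cC.
\end{equation}
It belongs to $\mathrm{PGL}_2^+(\Q)$, has level at most $n^5$, and $\omega_e^{-1}h$ is within $C\ell n^{-\alpha}$ of the identity.
\end{lemma}

\begin{proof}
Write $I(x)=\kappa x\kappa'^{-1}$. Then $h=\omega_e\kappa$ satisfies \eqref{eq:conj} by \eqref{eq:words}. Since $x_1,x_2$ generate the algebra $M_2(\R)$, the equations \eqref{eq:conj} amount to a linear system with integer coefficients whose solutions form a line. So $h$ is unique and rational.

Let $F$ be the span of $w_0,w_1,w_2$. These are independent integer matrices of norm at most $\beta^{2\ell}$. By Cramer's rule, the coordinates of a unit vector of $F$ in this basis are $O(\beta^{4\ell})$. With \eqref{eq:words}, this gives $\|I(x)-x\|\leq\zeta\|x\|$ on $F$, where $\zeta=C\ell n^{-\alpha}$. The determinant does not vanish identically on any three-dimensional subspace, so by compactness $F$ contains a unit vector $x_0$ with $|\det x_0|\geq c$. For $x\in Fx_0^{-1}$ we get
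\[ \kappa x\kappa^{-1}=I(xx_0)\,I(x_0)^{-1}=x+O(\zeta\|x\|). \]
The space $Fx_0^{-1}$ contains a plane of traceless matrices, and only scalars commute with such a plane. By compactness of the set of these planes, $\kappa/\|\kappa\|$ is within $C\zeta$ of a scalar. This proves the last claim, and shows that $\det h>0$.

Finally, the lattice spanned by $1,x_1,x_2,x_1x_2$ has index $M\leq C\beta^{16\ell}\leq n^5$ in $M_2(\Z)$, and $h$ conjugates it into $M_2(\Z)$. So $h$ conjugates $M\cdot M_2(\Z)$ into $M_2(\Z)$. If $N$ is the level of $h$, then $h\in\Gamma\,\mathrm{diag}(1,N)\,\Gamma$, and it follows that $N$ divides $M$.
\end{proof}

\subsection{Most classes are direct}

Let $e_0$ be uniform in $E$, let $(t_r)_{r\in\Z}$ be independent uniform letters of $\cA$, independent of $e_0$, and define $(e_r)_{r\in\Z}$ by $e_r=e_{r-1}t_r$. This walk is stationary, because each letter permutes $E$. By Lemma \ref{lem:good}, outside an event of negligible probability, $e_r$ is good for all $|r|\leq3\ell$. We write $\cC_{r,s}$ for the class of length $s-r$ from $e_r$ to $e_s$.

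\begin{lemma}\label{lem:direct}
Outside an event of negligible probability, $\cC_{0,2\ell-1}$, $\cC_{1,2\ell}$ and $\cC_{0,2\ell}$ are direct.
\end{lemma}

\begin{proof}
We work on the event that $e_r$ is good for $|r|\leq3\ell$. There are $|E|q^m$ paths of length $m$ and at most $|E|^2$ classes. So for $m\geq2\ell-1$, a given class of length $m$ along the walk fails to be rich with probability at most $|E|(\log n)^2/q^m$, which is negligible. By the remark on extensions above, it remains to show that the event that $\cC_{0,2\ell}$ is rich but not direct has negligible probability. We rely on two claims.

\medskip\noindent\textbf{Claim 1.} \emph{Write the elements of a rich class of length $3\ell$ as $w=aba'$ with $a,b,a'\in\cA^\ell$. If the class is not direct, then at most $Cq^\ell$ pairs $(a,a')$ occur.}

An isometry $I$ of determinant $-1$ has an eigenvector $z\neq0$ with $I(z)=-z$, because $\det(1+I)=\det(I)\det(1+I^{-1})=-\det(1+I)$. Hence $\langle z,w+\tilde w\rangle=0$ for all $w$ in the class. By \eqref{eq:words},
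\[ w+\tilde w=aMa',\qquad M=2b+O(\ell\eta\beta^{5\ell}). \]
The entries of $b$ are at least $1$, so $M$ has positive entries. Thus $w+\tilde w$ is a positive combination of the four products of a column of $a$ with a row of $a'$. It follows that the bilinear form $(\xi,\xi')\mapsto\langle z,\xi\xi'\rangle$ vanishes at some non-zero $\xi$ in the column cone of $a$ and some non-zero $\xi'$ in the row cone of $a'$.

Parametrize the directions of the positive quadrant by the vectors $(s,1-s)$ with $s\in[0,1]$. By Lemma \ref{lem:alphabet}, the column cones become $q^\ell$ intervals with disjoint interiors, and so do the row cones. The form becomes a non-zero function on $[0,1]^2$ that is affine in each variable. Its zero set is a union of at most two monotone arcs, so it meets $O(q^\ell)$ of the products of two such intervals. This proves Claim 1.

\medskip\noindent\textbf{Claim 2.} \emph{If $\cC_{0,\ell}$ and $\cC_{\ell,2\ell}$ are rich, then $\cC_{0,2\ell}$ is direct.}

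By item 1 of Lemma \ref{lem:rich}, we can choose $a_0,a\in\cC_{0,\ell}$ and $b_0,b\in\cC_{\ell,2\ell}$ such that the matrices $x=a_0^{-1}a$ and $x'=bb_0^{-1}$ do not commute. The four concatenations lie in $\cC_{0,2\ell}$, which is rich. Let $I$ be an isometry for this class, and set
\[ J(\xi)=\tilde a_0^{-1}\,I(a_0\,\xi\,b_0)\,\tilde b_0^{-1}. \]
Then $J$ is an isometry with the same determinant as $I$. It satisfies $J(1)=1$ and
\[ J(xx')=\tilde a_0^{-1}\tilde a\,\tilde b\,\tilde b_0^{-1}=J(x)J(x'). \]
If its determinant were $-1$, then $J(\xi)=\kappa\bar\xi\kappa^{-1}$ would reverse products, and $x$ and $x'$ would commute. This proves Claim 2.

\medskip
Now suppose that $\cC_{0,2\ell}$ is rich but not direct. Then so are $\cC_{-\ell,2\ell}$ and $\cC_{0,3\ell}$. By Claim 2, for at least one of these two windows, the class of the middle third is not rich. By Claim 1, the number of good paths of length $3\ell$ with these properties is at most $|E|^2\cdot Cq^\ell\cdot(\log n)^2$: we choose the endpoints, then the pair $(a,a')$, and then $b$ in a class that is not rich. Dividing by $|E|q^{3\ell}$ gives a negligible probability.
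\end{proof}

\subsection{Proof of Proposition \ref{prop:closing}}

\begin{proof}[Proof of Proposition \ref{prop:closing}]
Lift the walk to $\Gamma$ by choosing $\gamma_0\in e_0$ and setting $\gamma_r=\gamma_{r-1}t_r$. Let $m=2\ell-1$. Whenever $\cC_{r,r+m}$ is direct, define
\[ \Pi_r=\pi_2\circ h(\cC_{r,r+m})\circ\gamma_r^{-1}\colon\HH\to U_2. \]
Suppose that the walk is good on $[0,m+1]$ and that the three classes of Lemma \ref{lem:direct} are direct. The uniqueness in Lemma \ref{lem:rational} gives
\[ h(\cC_{0,m+1})=h(\cC_{0,m})\qquad\text{and}\qquad h(\cC_{0,m+1})\,t_1=\delta(e_0,t_1)\,h(\cC_{1,m+1}). \]
As $\delta(e_0,t_1)\in\Gamma_2$, we get $\Pi_0=\Pi_1$. By stationarity and a union bound, the maps $\Pi_{-m},\dots,\Pi_0,\Pi_1$ are defined and equal outside an event of negligible probability.

We next remove the dependence on the path. Given $e_0$, the map $\Pi_0\circ\gamma_0$ depends only on the letters $t_r$ with $r\geq1$, while $\Pi_{-m}\circ\gamma_0$ depends only on those with $r\leq0$. They are therefore conditionally independent. So the conditional probability that they are defined and equal is at most the conditional probability of the most likely value of $\Pi_0\circ\gamma_0$. For each $e$ from which a direct class of length $m$ starts, let $\Psi_e$ be such a most likely value, and set $\Pi(\gamma)=\Psi_e\circ\gamma^{-1}$ for $\gamma\in e$. Then $\Pi_0=\Pi(\gamma_0)$, and by stationarity $\Pi_1=\Pi(\gamma_1)$, outside an event of negligible probability.

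Hence, for each $t\in\cA$, the maps $\Pi(\gamma t)$ and $\Pi(\gamma)$ are defined and equal for all but a negligible proportion of the cosets $\Gamma_1\gamma$. There are $(\log n)^{O(1)}$ elements $s\in\Gamma$ with $d(i,si)\leq R$. By the Euclidean algorithm and item 1 of Lemma \ref{lem:alphabet}, each is a product of $(\log n)^{O(1)}$ elements of $\cA\cup\cA^{-1}$. So the $\Gamma_1$-invariant set
\[ \mathcal G=\{\gamma\in\Gamma:\ \Pi(\gamma s)\text{ is defined and equal to }\Pi(\gamma)\text{ whenever }d(i,si)\leq R\} \]
misses a negligible proportion of the cosets.

Let $\gamma\in\mathcal G$ and $e=\Gamma_1\gamma$. Then $\Pi(\gamma)=\pi_2\circ h\circ\gamma^{-1}$ with $h$ as in Lemma \ref{lem:rational}. Choose the lift $P_2$ so that $P_2\circ G_e=P\circ\gamma$, and consider the model $Q(\gamma)=P_2\circ h\circ\gamma^{-1}$. The map $P_2$ is $1$-Lipschitz, so \eqref{eq:G} and Lemma \ref{lem:rational} give
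\[ d(Q(\gamma),P)\leq n^{-\alpha/2}\qquad\text{on }B(\gamma i,R). \]
On the same ball, $P$ is within $n^{-\alpha/2}$ of an isometry by Lemma \ref{lem:schwarz}. Since $\pi_1$ is injective on $B(\gamma i,c)$, it follows that $\pi_0$ is injective on $B(P(\gamma i),c/2)$. Thus $Q(\gamma)$ is the only lift of $\Pi(\gamma)$ that is within $c/2$ of $P$ at $\gamma i$. This shows that $Q(\gamma)$ depends $\Gamma_1$-equivariantly on $\gamma$, and that $Q(\gamma)=Q(\gamma')$ for $\gamma,\gamma'\in\mathcal G$ with $d(\gamma i,\gamma'i)<R$.

Finally, let $\Omega=\bigcup_{\gamma\in\mathcal G}B(\gamma i,R/4)$, and set $Q_\tau=Q(\gamma)$ for $\tau\in B(\gamma i,R/4)$. This is a coherent family with the required closeness. A point outside $\Omega$ is either at distance at least $R/4$ from the orbit $\Gamma i$, or within $R/4$ of $\gamma i$ for some $\gamma\notin\mathcal G$. Points of the first kind have height at least $c(\log n)^5$, so they cover an area at most $Cn/(\log n)^5$ in $U_1$. Points of the second kind cover a negligible proportion of $U_1$. This completes the proof.
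\end{proof}

\end{document}
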